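\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\bl}{{\boldsymbol\ell}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[A local limit theorem for modular symbols]{A local limit theorem for modular symbols with a fixed denominator}
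\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Petridis and Risager proved that modular symbols are normally distributed on average over the denominator, and Kim and Lee have recently removed the average. We count the fractions $a/c$, with $c$ fixed, at which the modular symbol takes one prescribed value. We obtain the Gaussian asymptotic formula, also for the whole homology class and with $a/c$ in an interval, for all but $O(\exp((\log X)^{1-\kappa}))$ denominators up to $X$. For the same denominators the symbols are equidistributed to every modulus up to $(\log c)^{1/2-\varepsilon}$. The main step is a bound for individual Kloosterman sums twisted by modular symbols.
\end{abstract}
\maketitle

\section{Introduction}
Modular symbols record the periods of weight two cusp forms, and through them the central values of twisted $L$-functions. Their values form a discrete set, so one can ask how often a given value occurs. We answer this question for the fractions with one fixed denominator, for all denominators outside a very thin set.

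Fix a level $q$ and one-forms $\alpha_i=\Re(f_i(z)dz)$, $1\le i\le n$, with $f_i\in S_2(\G_1(q))$. We assume that the periods of $\alpha=(\alpha_1,\dots,\alpha_n)$ over $\G_1(q)$ form exactly the lattice $\Z^n$, and we put
\[
[r]=\int_{i\infty}^r\alpha\in\R^n,\qquad r\in\Q/\Z .
\]
With $n=1$ this covers, up to scaling, the plus and minus symbols of any elliptic curve over $\Q$. When $n$ is twice the genus of $X_1(q)$, the vector $[r]$ is the homology class of the path from $\infty$ to $r$.

The starting point is the following prediction, see \cite{MR} and \cite[Conj.~B]{LS}.

\begin{conj}[Mazur--Rubin]\label{conj}
Let $E/\Q$ be an elliptic curve, and consider its normalized plus or minus symbols at the reduced fractions $a/c$. As $c\to\infty$,
\begin{enumerate}
\item[(i)] after division by $\sqrt{\log c}$ they become normally distributed;
\item[(ii)] they become equidistributed modulo every odd prime $p$ of good ordinary reduction for which $E[p]$ is irreducible.
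\end{enumerate}
\end{conj}

Petridis and Risager \cite{PR} proved (i) on average over $c$, for squarefree level and with $a/c$ restricted to any interval. Extensions and other proofs are in \cite{No,BD,LS}. Part (ii) was proved on average by Lee and Sun \cite{LS} and by Constantinescu and Nordentoft \cite{CN}. For individual denominators, Kim and Lee \cite{KL} have proved (i). He and Yan \cite{HY} have shown that every admissible residue occurs when $c$ is a large power of a fixed prime.

A local limit theorem refines both parts at once, but does not follow from them. For the Euclidean algorithm, on average over the denominator, such a theorem is due to Baladi and Vall\'ee \cite{BV}. To state ours, let $a_0$ be an integer prime to $(c,q)$ and put
\[
\Omega(c,a_0)=\{a/c\bmod 1:\ (a,c)=1,\ a\equiv a_0\bmod (c,q)\}.
\]
If $(c,q)=1$ these are all the reduced fractions with denominator $c$. The cusps in $\Omega(c,a_0)$ are equivalent under $\G_1(q)$, so their symbols lie in one coset $\Lambda(c,a_0)$ of $\Z^n$. Define the positive definite matrix
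\[
\Sigma_{ij}=\frac{4}{\operatorname{vol}(\G_1(q)\backslash\HH)}\int_{\G_1(q)\backslash\HH}\Re(f_i\overline{f_j})\,dx\,dy .
\]
For $n=1$ the number $(2\pi i)^2\Sigma$ is the variance slope of \cite{PR}.

\begin{theorem}\label{llt}
Let $\varepsilon>0$. There are $\kappa>0$ and a set $\mathcal E$ of positive integers with
\begin{equation}\label{thin}
\#\{c\in\mathcal E:c\le X\}\ll\exp\big((\log X)^{1-\kappa}\big)
\end{equation}
such that for $c\notin\mathcal E$, uniformly in $a_0$, in intervals $I\subseteq\R/\Z$ and in $m\in\Lambda(c,a_0)$,
\[
\frac{\#\{r\in\Omega(c,a_0)\cap I:[r]=m\}}{\#\Omega(c,a_0)}
=\frac{|I|\exp\Big(-\dfrac{m\cdot\Sigma^{-1}m}{2\log c}\Big)+O\big((\log c)^{-1/2+\varepsilon}\big)}{(2\pi\log c)^{n/2}\sqrt{\det\Sigma}} .
\]
\end{theorem}

The bound \eqref{thin} is smaller than every power of $X$. So the theorem applies, for instance, to almost all primes and to almost all $k$th powers, for every $k$. For residue classes we get a much smaller error.

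\begin{theorem}\label{residues}
With the same $\kappa$ and $\mathcal E$, let $c\notin\mathcal E$ and $1\le N\le(\log c)^{1/2-\varepsilon}$. Then, uniformly in $N$, $a_0$, $I$ and $m\in\Lambda(c,a_0)$,
\[
\#\{r\in\Omega(c,a_0)\cap I:[r]\in m+N\Z^n\}=\frac{\#(\Omega(c,a_0)\cap I)}{N^n}+O\big(c\,e^{-\frac12(\log c)^\kappa}\big).
\]
\end{theorem}

The exponent $1/2$ in the range of $N$ is best possible, since the symbols have typical size $\sqrt{\log c}$. Both theorems rest on a bound for the twisted Kloosterman sums
\[
S(c,a_0;t,h)=\sum_{r\in\Omega(c,a_0)}e(t\cdot[r]+hr),\qquad t\in\R^n,\ h\in\Z,
\]
where $e(x)=e^{2\pi ix}$. We write $\norm{t}_\Z$ for the distance from $t$ to $\Z^n$.

\begin{theorem}\label{sums}
For every sufficiently small $\kappa>0$ there is a set $\mathcal E$ satisfying \eqref{thin} such that
\[
|S(c,a_0;t,h)|\le c\,e^{-(\log c)^\kappa}
\]
for all $c\notin\mathcal E$, all $a_0$, all $|h|\le e^{(\log c)^\kappa}$ and all $t$ with $\norm t_\Z\ge(\log c)^{-1/2+3\kappa}$.
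\end{theorem}

\begin{remark}
The proof of Theorem \ref{sums} starts from the fact that multiplication by a suitable integer $\ell$ permutes $\Omega(c,a_0)$. If the sum is large for the form $\omega=t\cdot\alpha$, it is therefore large for many dilates $\omega(\ell z)$. When this happens for many $c$, we chain the corresponding matrices into a walk in $\HH$. This shows that a random signed sum of dilates has a small twisted Laplace eigenvalue with too high a probability. The delicate point is to bound this probability uniformly in the primes dividing $\ell$. A local limit theorem needs a saving of more than $(\log c)^{n/2}$, and for this we let the number of primes grow with $c$.

The idea of amplifying one noncongruence object by its dilates, and separating these with Ihara's lemma, is taken from Calegari, Dimitrov and Tang \cite{CDT}. Our Lemma \ref{ihara} is a variant of \cite[Lemma 4.6.3]{CDT} and \cite[Prop.~2.5]{HY}.
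\end{remark}

\begin{remark}
Theorems \ref{residues} and \ref{sums} use only classical inputs. For Theorem \ref{llt} we also need the normal law with a rate and with the restriction to $I$. We prove this along the lines of Shkredov \cite{Sh} and Kim and Lee \cite{KL}. Like \cite{KL}, this step quotes the flattening theorem in Zhang's preprint \cite{Zh}.
\end{remark}

\begin{remark}
We expect that no exceptional set is needed, but we cannot prove this. Our walk needs many denominators of the same size. In particular we do not prove Conjecture \ref{conj}(ii) for every denominator, and we say nothing about the powers of one prime. Unlike \cite{PR}, we do not treat general Fuchsian groups.
\end{remark}

\begin{remark}
Section \ref{prelim} fixes notation and lists the classical results we use. Section \ref{walks} passes from large sums to small eigenvalues, and Section \ref{eigen} shows that these are rare. Theorem \ref{sums} is proved in Section \ref{minor}. Section \ref{major} treats the frequencies near the origin, and Section \ref{distribution} contains the proofs of Theorems \ref{llt} and \ref{residues}.
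\end{remark}

\section{Modular symbols and twisted Laplacians}\label{prelim}
Implied constants, and constants called $C$, may depend on $q$, $\alpha$ and $\kappa$. Note that $q\ge11$, since $X_1(q)$ has positive genus. We put $u(x)=\sm1x01$, and $B(z,\rho)$ is a hyperbolic ball.

\subsection{Forms and characters}
If a function on $\HH$ is invariant under a congruence subgroup, we take its mean and its $L^2$-norm $\norm\cdot$ with respect to the hyperbolic \emph{probability} measure on the quotient. These do not depend on the subgroup and are preserved by $\mathrm{GL}_2^+(\Q)$. The same applies to one-forms, whose pointwise length $|\eta|$ is taken in the hyperbolic metric.

A \emph{cuspidal form} is a form $\eta=\Re(f(z)dz)$, where $f$ is a cusp form of weight two for a congruence subgroup. It is bounded and harmonic. If it is invariant under $\G(M)$, then
\[
\chi_\eta(\gamma)=e\Big(\int_z^{\gamma z}\eta\Big)
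\]
is a character of $\G(M)$, trivial on parabolic elements. Here $z$ is any point or cusp. Let $\lambda_M(\eta)$ be the bottom of the spectrum of $-\Delta=-y^2(\partial_x^2+\partial_y^2)$ on square integrable functions with $F(\gamma z)=\chi_\eta(\gamma)F(z)$ for $\gamma\in\G(M)$. The spectrum below $1/4$ is discrete.

Let $\mathcal A_\rho$ be the operator of averaging over balls of radius $\rho$. The usual bound for spherical functions shows that, uniformly for $0<\delta\le3/16$,
\begin{equation}\label{ball}
\norm{\mathcal A_\rho}\ll e^{-\delta\rho}\quad\text{on the part of the spectrum in }[\delta,\infty).
\end{equation}
The \emph{height} of $z$ is the largest imaginary part in $\SL(\Z)z$. The projection of $B(z,1)$ to $\G(M)\backslash\HH$ has multiplicity bounded by a constant times the height of $z$.

\subsection{Results on congruence subgroups}
We write $\chi^g(\gamma)=\chi(g\gamma g^{-1})$. Let $M\ge3$.
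\begin{itemize}
\item[(S)] On functions of mean zero on $\G(M)\backslash\HH$ the spectrum of $-\Delta$ lies in $[3/16,\infty)$, by Selberg \cite{Sel}. Hence $\norm{\mathcal A_1}$ is bounded there by an absolute constant less than $1$.
\item[(M)] There are absolute constants $C,\theta>0$ with the following property. If $F,F'\in L^2(\G(M)\backslash\HH)$ have mean zero and the entries of $g\in\SL(\Q)$ have least common denominator $N$, then
\[
|\langle F\circ g,F'\rangle|\le M^CN^{-\theta}\norm F\norm{F'}.
\]
This is the decay of matrix coefficients given by the Gelbart--Jacquet bound \cite{GJ}, see \cite{COU} and \cite[\S3]{GMO}.
\item[(W)] A character of $\G(M)$ that is trivial on some congruence subgroup, and on all $\SL(\Z)$-conjugates of $u(M)$, is trivial \cite{Wo}.
\item[(C1)] Let $p\nmid M$ be prime and $\G^*(M)=\sm100p\G(M)\sm100p^{-1}$. The principal congruence subgroup of level $M$ in $\SL(\Z[1/p])$ is the amalgam of $\G(M)$ and $\G^*(M)$ along their intersection \cite[II.1.4]{Trees}. Its subgroups of finite index are congruence subgroups \cite{Se}.
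\item[(C2)] Let $\chi$ be a character of $\G(M)$ of finite order. If for each $g\in\SL(\Q)$ we have $\chi^g=\chi$ on some congruence subgroup, then $\chi$ is trivial on a congruence subgroup. This says that the congruence kernel of $\SL(\Z)$ has no nontrivial quotient centralized by $\SL(\Q)$, see \cite{Mo} and \cite[\S2]{Se}.
\end{itemize}

\subsection{Matrices attached to fractions}
Let $\gamma=\sm abcd\in\SL(\Z)$ with $c>0$, and let $y\ge1/c$. Since $\gamma(-d/c+iy)=a/c+i/(c^2y)$, every cuspidal form satisfies
\begin{equation}\label{split}
\int_{i\infty}^{a/c}\eta=\int_{i\infty}^{a/c+iy}\eta-\int_{i\infty}^{-d/c+iy}\gamma^*\eta+O\big(\norm\eta_\infty\log(cy)\big).
\end{equation}
Taking $y=1/c$ we see that $[a/c]\ll\log 2c$.

\begin{lem}\label{lifts}
Let $M=qM_1$ with $(M_1,q)=1$. Let $\mathcal C$ be a set of positive integers, prime to $M_1$ and all congruent modulo $M$. To each $r\in\bigcup_{c\in\mathcal C}\Omega(c,a_0)$ we can attach $\gamma_r=\sm abcd\in\SL(\Z)$ with $c>0$,
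\[
a/c\equiv r\bmod1,\qquad a/c,\ -d/c\in[0,M),\qquad a\equiv d\equiv0\bmod M_1,
\]
in such a way that all the $\gamma_r$ are congruent modulo $M$.
\end{lem}
\begin{proof}
Adding a multiple of $c$ to $a$, we arrange that $a\equiv a_0\bmod q$, $M_1\mid a$ and $0\le a<cM$. The first column is now fixed modulo $M$. Choose one element of $\SL(\Z/M\Z)$ with this first column and with $d\equiv0\bmod M_1$. Any matrix with the same first column is brought to it by right multiplication by a power of $u(1)$. A power of $u(M)$ then puts $-d/c$ in $[0,M)$.
\end{proof}

\section{From large sums to small eigenvalues}\label{walks}
In this section and the next we fix $t\in\R^n$, a rational number $\beta$ with denominator $c_0$, and a set $\cL$ of $L$ positive integers. We put
\[
\omega=t\cdot\alpha,\qquad g_\ell(z)=\ell z+\beta,\qquad\omega_\ell=g_\ell^*\omega,\qquad M_1=c_0^2\operatorname{lcm}(\cL),\qquad M=qM_1,
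\]
and we assume $(M_1,q)=1$. Each $\omega_\ell$ with $\ell\in\cL$ is invariant under $\G(M)$, because $g_\ell$ is given by an integer matrix of determinant $\ell c_0^2$. For $\bl,\bl'\in\cL^j$ let
\[
\omega_{\bl,\bl'}=\sum_{i=1}^j(\omega_{\ell_i}-\omega_{\ell'_i}).
\]
Let $\Pi(j,\delta)$ be the proportion of pairs $(\bl,\bl')$ with $\lambda_M(\omega_{\bl,\bl'})\le\delta$.

\begin{prop}\label{chain}
Let $\mathcal C\subset(X,2X]$ be as in Lemma \ref{lifts}, with $R\ge M$ elements. Let $0<\tau\le1$ and let $h\in\Z$ satisfy $100|h|R\max\cL\le\tau X$. Suppose that
\begin{equation}\label{biased}
\Big|\sum_{c\in\mathcal C}\sum_{r\in\Omega(c,a_0)}e\big(t\cdot[\ell r+\beta]+h\ell r\big)\Big|\ge\tau RX\qquad\text{for all }\ell\in\cL .
\end{equation}
Then, for all integers $j,k\ge1$ and all $0<\delta\le3/16$,
\[
(\tau/C)^{8jk}\le X^3\big(\Pi(j,\delta)+(R/M)^{-4k\delta}\big).
\]
\end{prop}

\begin{proof}
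Put $Y=R/M$ and $y=Y/X\le1$. We use the matrices $\gamma_r$ of Lemma \ref{lifts}, of which there are at most $2RX$.

\emph{Step 1: a graph.} Fix $c,c'\in\mathcal C$ and count the pairs $r\ne r'$ with these denominators and with $|a/c-a'/c'|\le1/(XY)$. Write $a=M_1a_1$ and $a'=M_1a_1'$. Then $0\le a_1<qc$ and
\[
0<|a_1c'-a_1'c|\le4qX/R .
\]
The value of $a_1c'-a_1'c$ is a multiple of $(c,c')$, and each value occurs at most $q(c,c')$ times. So there are $O(X/R)$ such pairs, and $O(RX)$ after summing over $c,c'$. The same holds with $d$ in place of $a$. Hence there is an integer $K\ll1/\tau$ such that, after discarding at most $\tau RX/4$ fractions,
\begin{equation}\label{spread}
\begin{gathered}
\text{an interval of length $1/(XY)$ contains}\\ \text{at most $K$ of the $a/c$ and at most $K$ of the $-d/c$.}
\end{gathered}
\end{equation}

Form a bipartite multigraph in which each side consists of the integers in $[0,M/y)$. Each side has $V\le2RX/Y^2$ vertices. Every remaining $r$ gives an edge from $v=\lfloor a/(cy)\rfloor$ on the left to $v'=\lfloor-d/(cy)\rfloor$ on the right. By \eqref{spread} all degrees are at most $2KY^2$.

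Put $z_v=vy+iy$. The formula $\gamma_rz=a/c-c^{-2}(z+d/c)^{-1}$ shows that $\gamma_rz_{v'}$ is at bounded distance from $a/c+i/(XY)$. Similarly $\gamma_r^{-1}z_v$ is at bounded distance from $-d/c+i/(XY)$. Therefore
\begin{equation}\label{step}
\dist(z_v,\gamma_rz_{v'})\le2\log Y+O(1).
\end{equation}
Moreover, by \eqref{spread}, a given ball of radius $1$ contains $\gamma_rz_{v'}$ for only $O(K)$ edges $r$, and contains $\gamma_r^{-1}z_v$ for only $O(K)$ edges $r$.

\emph{Step 2: a lower bound.} Let $\gamma_0$ be one of the $\gamma_r$ and put $\chi_\ell=\chi_{\omega_\ell}$. Up to a factor of modulus one independent of $r$, the number $\chi_\ell(\gamma_r\gamma_0^{-1})$ equals $e(t\cdot[\ell r+\beta])$. Let $A_\ell$ be the $V\times V$ adjacency matrix with these weights, and let $\xi_\ell(v)=e(-h\ell vy)$. Replacing $e(h\ell r)$ by $e(h\ell vy)$ in \eqref{biased} costs at most $\tau RX/4$. Thus, for the standard inner product,
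\[
|\langle A_\ell\mathbf1,\xi_\ell\rangle|\ge\tau RX/2\ge\tau VY^2/4 .
\]
The inequalities of Cauchy--Schwarz and Jensen give
\[
\langle(A_\ell A_\ell^*)^k\xi_\ell,\xi_\ell\rangle\ge V(\tau Y^2/4)^{2k}.
\]
The left side is a sum over walks $w=(r_1,\dots,r_{2k})$ between left vertices $v_0,v_1$. After averaging over $\ell$, the walk $w$ contributes $\psi(\gamma_w)$, where
\[
\gamma_w=\gamma_{r_1}\gamma_{r_2}^{-1}\cdots\gamma_{r_{2k-1}}\gamma_{r_{2k}}^{-1}\in\G(M),\qquad
\psi(\gamma)=\frac1L\sum_{\ell\in\cL}\overline{\xi_\ell(v_0)}\xi_\ell(v_1)\chi_\ell(\gamma).
\]
There are at most $V(2KY^2)^{2k}$ walks. By H\"older's inequality we can fix $v_0$ and $v_1$, and hence $\psi$, so that
\begin{equation}\label{lower}
\sum_{w:\,v_0\to v_1}|\psi(\gamma_w)|^{2j}\ge V^{-1}(2KY^2)^{2k}\Big(\frac\tau{8K}\Big)^{4jk}.
\end{equation}

\emph{Step 3: an upper bound.} Lift $w$ to points $\zeta_0,\dots,\zeta_{2k}$ of $\HH$. Here $\zeta_i$ is obtained by applying the product of the first $i$ factors of $\gamma_w$ to $z_v$, where $v$ is the vertex reached after $i$ steps. Thus $\zeta_0=z_{v_0}$ and $\zeta_{2k}=\gamma_wz_{v_1}$. Put
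\[
G(x)=\sum_{\gamma\in\G(M)}|\psi(\gamma)|^{2j}\,1_{B(\gamma z_{v_1},1)}(x),\qquad x\in\HH .
\]
Let $x_0\in B(\zeta_0,1)$ and $x_1,\dots,x_{2k}\in\HH$. By Step 1, applied one edge at a time, at most $(CK)^{2k}$ walks have $x_i\in B(\zeta_i,1)$ for all $i$. For each of them $|\psi(\gamma_w)|^{2j}\le G(x_{2k})$. If there is such a walk, then \eqref{step} gives $\dist(x_{i-1},x_i)\le\rho$ for all $i$, where $\rho=2\log Y+C$. Integrating over all the $x_i$ we find
\begin{equation}\label{upper}
\sum_{w:\,v_0\to v_1}|\psi(\gamma_w)|^{2j}\le(CKY^2)^{2k}\int_{B(z_{v_0},1)}\mathcal A_\rho^{2k}G .
\end{equation}
Now expand $|\psi|^{2j}$. Then $G$ is an average over $(\bl,\bl')$, with coefficients of modulus one, of the functions $\sum_\gamma\chi(\gamma)1_{B(\gamma z_{v_1},1)}$, where $\chi$ is the character of $\omega_{\bl,\bl'}$. Such a function is $\chi$-automorphic. The points $z_{v_0},z_{v_1}$ have height at most $1/y\le X$. So its contribution to the integral is $O(X\norm{\mathcal A_\rho}^{2k})$, the norm being taken on $\chi$-automorphic functions. By \eqref{ball} the integral in \eqref{upper} is at most $C^kX(\Pi(j,\delta)+Y^{-4k\delta})$. We compare this with \eqref{lower}, using $V\ll X^2$ and $K\ll1/\tau$.
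\end{proof}

\section{Small eigenvalues for sums of dilates}\label{eigen}
We give two bounds for $\Pi(j,\delta)$, according to the size of $t$.

\subsection{Small forms}
\begin{lem}\label{perturb}
If $\eta$ is a cuspidal form for $\G(M)$ and $\norm\eta_\infty\le1/40$, then $\lambda_M(\eta)\ge\pi^2\norm\eta^2$.
\end{lem}
\begin{proof}
The number $\lambda_M(\eta)$ is the infimum of $\norm{dF+2\pi iF\eta}^2$ over smooth compactly supported $F$ on $\G(M)\backslash\HH$ with $\norm F=1$. Write $F=F_0+F_1$, where $F_0$ is the mean. As $\eta$ is co-closed, it is orthogonal to $dF$. By (S),
\[
\norm{dF+2\pi iF_0\eta}^2=\norm{dF}^2+4\pi^2|F_0|^2\norm\eta^2\ge\max\big(\norm{dF}^2,4\pi^2\norm\eta^2\big).
\]
Also by (S), $\norm{2\pi F_1\eta}\le\frac12\norm{dF}$. The triangle inequality finishes the proof.
\end{proof}

\begin{prop}\label{smallt}
Let $\beta=0$, and let $\cL$ be the set of divisors of a squarefree number whose prime factors exceed $(4j)^4$. If $0<\norm\omega_\infty\le1/(80j)$, then $\Pi(j,\norm\omega^2)\le j!\,L^{-j}$.
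\end{prop}
\begin{proof}
Let $\ell\ne\ell'$, and suppose that the prime $p$ divides $\ell$ but not $\ell'$. The forms $\omega_{\ell/p}$ and $\omega_{\ell'}$ live on some $X_1(N)$ with $p\nmid N$. The orthogonal projection of $\omega_\ell$ to this level is $(p+1)^{-1}T_p^*\omega_{\ell/p}$, and the Hecke operator $T_p$ has norm at most $2\sqrt p$ in weight two. So $|\langle\omega_\ell,\omega_{\ell'}\rangle|\le\norm\omega^2/(8j^2)$. Unless $\bl'$ is a permutation of $\bl$, it follows that $\norm{\omega_{\bl,\bl'}}^2\ge\norm\omega^2/2$. Now apply Lemma \ref{perturb}.
\end{proof}

\subsection{Differences of modular symbols}
For larger $t$ we isolate one dilate by the difference operators $\nabla_x=u(x)^*-1$. We first show that they lose no information.

\begin{lem}\label{ihara}
Let $N\ge3$, let $p\nmid6N$ be prime, and let $x\in\Q$ have denominator $p$. Let $\chi$ be a character of $\G(N)$ of finite order, trivial on parabolic elements. If $\chi^{u(x)}=\chi$ on a congruence subgroup, then $\chi=1$.
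\end{lem}
\begin{proof}
Let $\mathcal G$ be the group of $g\in\SL(\Q)$ with $\chi^g=\chi$ on some congruence subgroup. It contains $\G(N)$ and $u(Nx)$. The group $\G_B=\G(N)\cap\G^*(N)$ is the preimage of a Borel subgroup of $\G^*(N)/\G^*(Np)=\SL(\mathbb F_p)$, so it is maximal in $\G^*(N)$. Since $u(Nx)\in\G^*(N)\setminus\G_B$, we get $\G^*(N)\subset\mathcal G$.

By (W), applied to $\chi^g/\chi$, the restriction of $\chi$ to $\G^*(Np)$ is invariant under every $g\in\G^*(N)$. As $\SL(\mathbb F_p)$ has trivial Schur multiplier, this restriction extends to a character $\chi_*$ of $\G^*(N)$. On $\G_B$ the quotient $\chi/\chi_*$ factors through the Borel subgroup. Since $p\ge5$, it depends only on the diagonal entries modulo $p$.

Let $g\in\SL(\Z_{(p)})$ be upper triangular modulo $p$. For a suitable multiple $N'$ of $N$ prime to $p$, conjugation by $g$ maps $\G(N')$ into $\G(N)$ and $\G^*(N')$ into $\G^*(N)$. On $\G(N')\cap\G^*(N')$ it preserves the diagonal entries modulo $p$, so $\chi^g/\chi$ and $\chi_*^g/\chi_*$ agree there. By (C1) they come from one character of the amalgam, which has finite order and is thus trivial on a congruence subgroup. Hence $g\in\mathcal G$.

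These elements $g$ and $\G(N)$ generate $\SL(\Z_{(p)})$. With $\G^*(N)$ they generate its conjugate by $\sm100p$. The two groups generate $\SL(\Q)$, so $\mathcal G=\SL(\Q)$. Now (C2) and (W) give $\chi=1$.
\end{proof}

\begin{cor}\label{surj}
Let $x_1,x_2,x_3\in\Q$ have as denominators distinct primes $p_1,p_2,p_3$ not dividing $6q$. If the periods of $\nabla_{x_1}\nabla_{x_2}\nabla_{x_3}\alpha$ over a congruence subgroup lie in $\Z^n$, then they generate $\Z^n$.
\end{cor}
\begin{proof}
Otherwise there is $t'\in\Q^n\setminus\Z^n$ such that, with $\eta=t'\cdot\alpha$, the character of $\nabla_{x_1}\nabla_{x_2}\nabla_{x_3}\eta$ is trivial on a congruence subgroup. Lemma \ref{ihara} with $N=qp_2^2p_3^2$ shows that the character of $\nabla_{x_2}\nabla_{x_3}\eta$ is trivial. Two more applications show that $\chi_\eta$ is trivial on $\G(q)$. This group and $u(1)$ generate $\G_1(q)$, so $t'\in\Z^n$, a contradiction.
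\end{proof}

\subsection{Almost constant automorphic functions}
For a continuous function $F$ on $\HH$ with $|F|\le1$, define its \emph{defect}
\[
\cD F(z)=(1-|F(z)|)^2+\sup_{\dist(z',z)\le2}|F(z')-F(z)|^2\le5 .
\]
The defect of a product of $k$ such functions is at most $k$ times the sum of their defects.

\begin{lem}\label{ground}
If $\lambda_M(\eta)\le\delta\le3/16$, then there is a continuous $\chi_\eta$-automorphic $F$ with $|F|\le1$ such that $\cD F$ has mean $O(\delta)$.
\end{lem}
\begin{proof}
Take an eigenfunction $\varphi$ with $\norm\varphi=1$ and $\norm{d\varphi}^2\le\delta$. Applying (S) to $|\varphi|$ gives $\norm{1-|\varphi|}^2\ll\delta$. The form $d\varphi$ is an eigenform of the Hodge Laplacian with bounded eigenvalue. So $\sup_{B(z,2)}|d\varphi|^2\ll\int_{B(z,3)}|d\varphi|^2$ by interior regularity. We take $F=\varphi/\max(1,|\varphi|)$, which is a $1$-Lipschitz function of $\varphi$.
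\end{proof}

A small mean defect does not force the character to be close to $1$, since the defect may be concentrated on a small part of a surface of large level. The next lemma shows that this is the only obstruction.

\begin{lem}\label{local}
Let $12\mid N$, and let $\chi$ be a unitary character of $\G=\G(N)$, trivial on parabolic elements. Let $F$, continuous with $|F|\le1$, be $\chi$-automorphic for a principal congruence subgroup $\G'\subset\G$. Suppose that $\cD F\le G$, where $G$ is bounded and $\G'$-invariant with mean at most $\delta$. Suppose also that the projection of $G$ to the $\G$-invariant functions of mean zero has norm at most $\delta N^{-10}$. Then $\G$ is generated by elements $\gamma$ with
\[
\dist(i,\gamma i)\ll\log N,\qquad|\chi(\gamma)-1|\ll\sqrt\delta\log N .
\]
\end{lem}
\begin{proof}
Every element of $\SL(\Z/N\Z)$ has a lift $\sigma$ with entries $O(N^3)$. By Schreier's lemma $\G$ is generated by matrices with entries $O(N^6)$. Let $\mathcal B=B(i,16\log N+C)$ with $C$ large. This ball contains $\gamma i$ when $\gamma$ is one of these generators, or one of the elements $\sigma u(Nk)\sigma^{-1}$ with $1\le k\le2N$. It covers at least half of $\G\backslash\HH$, and its points have height $O(N^{16})$. Put $\delta_1=\sqrt\delta\log N$. We may assume that $\delta_1$ is small.

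Let $\varrho$ be the right regular representation on $L^2(\G'\backslash\G)$, with the uniform probability measure. The vector $\mathbf F(z)=(\overline{\chi(\gamma)}F(\gamma z))_{\gamma\in\G'\backslash\G}$ satisfies
\[
\mathbf F(\gamma z)=\chi(\gamma)\varrho(\gamma)\mathbf F(z),\qquad\gamma\in\G .
\]
Let $G_\G$ be the average of $G\circ\gamma$ over $\G'\backslash\G$. For $\dist(z,z')\le2$ we have
\begin{equation}\label{vector}
(1-\norm{\mathbf F(z)})^2+\norm{\mathbf F(z')-\mathbf F(z)}^2\le G_\G(z).
\end{equation}
The area of $\G\backslash\HH$ is $O(N^3)$. So for $z\in\mathcal B$, by Cauchy--Schwarz,
\[
\int_{B(z,1)}G_\G\ll\delta+(N^{16}N^3)^{1/2}\delta N^{-10}\ll\delta .
\]
We apply \eqref{vector} at a point of $B(z,1)$ where $G_\G\ll\delta$, and move along geodesics in unit steps. This gives
\begin{equation}\label{flat}
\norm{\mathbf F(i)}=1+O(\delta_1),\qquad\mathbf F(z)=\mathbf F(i)+O(\delta_1)\quad(z\in\mathcal B).
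\end{equation}

The operator $Q(z)=\mathbf F(z)\mathbf F(z)^*$ satisfies $Q(\gamma z)=\varrho(\gamma)Q(z)\varrho(\gamma)^{-1}$. So $Q$ is $\G'$-invariant, and its mean $Q_0$ commutes with $\varrho$. We use the Hilbert--Schmidt norm. By \eqref{vector} the mean of $\norm{Q-\mathcal A_1Q}^2$ is $O(\delta)$. By (S) the same holds for the $\G$-invariant function $\norm{Q-Q_0}^2$. This function is therefore $O(\delta)$ somewhere in $\mathcal B$, and \eqref{flat} gives $Q_0=Q(i)+O(\delta_1)$.

Hence the largest eigenvalue of $Q_0$ is simple, with a unit eigenvector $\mathbf F(i)+O(\delta_1)$. The group $\G/\G'$ acts on this vector by a character $\vartheta$. By \eqref{flat},
\begin{equation}\label{near}
\chi(\gamma)\vartheta(\gamma)=1+O(\delta_1)\qquad\text{if }\gamma\in\G,\ \gamma i\in\mathcal B .
\end{equation}

It remains to show that $\vartheta=1$. Define $x\in\widehat\Z^\times$ to be $1+N$ at the primes dividing $N$, and $2$ at the others. Then $x^2-1\in2N\widehat\Z^\times$. The matrix $\operatorname{diag}(x,x^{-1})$ lies in the congruence closure of $\G$ and conjugates $u(N)$ to $u(Nx^2)$. Hence each $\vartheta(\sigma u(N)\sigma^{-1})$ is a root of unity of order dividing $2N$. By \eqref{near} all its powers are $1+O(\delta_1)$, so it equals $1$. Now (W) applies.
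\end{proof}

\subsection{Counting small eigenvalues}
\begin{prop}\label{larget}
There is an absolute integer $s\ge1$ such that the following holds for large $P$. Let $\mathcal P$ be a set of $2\nu\ge16$ primes in $[P,2P]$, and let
\[
\cL=\Big\{\prod_{p\in\mathcal P}p^{2se_p}:0\le e_p<J\Big\}.
\]
Suppose that $0<\delta\le3/16$ and
\[
\norm t_\Z\ge\sqrt\delta(\log P)^{2n+2},\qquad j\ge P^{64}\delta^{-2},\qquad J^2\ge400j .
\]
Then $\Pi(j,\delta)\le e^{-j\nu}$.
\end{prop}

\begin{proof}
Fix $\bl'$. Call $\bl$ \emph{bad} if $\lambda_M(\omega_{\bl,\bl'})\le\delta$. For each bad $\bl$ choose $F_\bl$ as in Lemma \ref{ground}.

\emph{Step 1: irregular dilates.} Let $D$ be a product of three distinct primes of $\mathcal P$. For $\ell\in\cL$ let $\pr_{\ell,D}$ be the orthogonal projection to the space of functions $z\mapsto F(Dg_\ell(z))$, where $F\in L^2(\G(12qD)\backslash\HH)$ has mean zero. The coordinates $Dg_\ell(z)$ and $Dg_{\ell'}(z)$ differ by a triangular element of $\SL(\Q)$ with diagonal entries $(\ell/\ell')^{\pm1/2}$. Its denominator is at least $\prod p^{s|e_p-e_p'|}$. By (M),
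\[
\sum_{\ell'\ne\ell}\norm{\pr_{\ell,D}\pr_{\ell',D}}\le(12qD)^C\big((1+4P^{-s\theta})^{2\nu}-1\big)\le1
\]
if $s$ is a large constant, since $2\nu\le P$. Schur's test then gives $\sum_\ell\norm{\pr_{\ell,D}G}^2\le2\norm G^2$ for every $G$.

For bad $\bl$, let $\mathcal I(\bl)$ be the set of $\ell\in\cL$ such that
\[
\norm{\pr_{\ell,D}\cD F_\bl}>\delta(12qD)^{-10}\quad\text{for some }D .
\]
Then $\#\mathcal I(\bl)\ll P^{63}\delta^{-2}$, so $\#\mathcal I(\bl)\le j/8$.

\emph{Step 2: labels.} Split $\mathcal P$ into $\nu$ ordered pairs. For a pair $(p_1,p_2)$, call $(e_{p_1},e_{p_2})$ the \emph{label} of $\ell$. For a random $\bl\in\cL^j$, the probability that at least $j/2$ entries repeat the label of an earlier entry is at most $2^j(j/J^2)^{j/2}\le10^{-j}$. These events are independent for different pairs. We set aside the tuples for which all of them occur, a proportion at most $10^{-j\nu}$.

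For each remaining bad $\bl$ we can choose a pair and a set $A$ of at least $3j/8$ indices, such that the $\ell_i$ with $i\in A$ have distinct labels and lie outside $\mathcal I(\bl)$. We call
\[
\text{the pair},\qquad A,\qquad\mathcal I(\bl),\qquad(\ell_i)_{i\notin A}
\]
the \emph{record} of $\bl$. We claim that the record determines the set $\{\ell_i:i\in A\}$. Granting this, the remaining bad tuples form a proportion at most
\[
\nu\,2^j(2L)^{j/8}L^{5j/8}j!\,L^{-j}\le(8j)^jJ^{-j\nu/2}\le J^{-j\nu/4},
\]
because $L=J^{2\nu}$. The proposition follows.

\emph{Step 3: proof of the claim.} Suppose that $\bl$ and $\tilde\bl$ have the same record but give different sets. Let $Z$ be the symmetric difference of these sets. Then $Z$ does not meet $\mathcal I(\bl)=\mathcal I(\tilde\bl)$, and $F_\bl\overline{F_{\tilde\bl}}$ is automorphic for the character of a form $\eta=\sum_{\ell\in Z}\pm\omega_\ell$.

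At most two elements of $Z$ have the lexicographically least label. If there are two, choose $p_3\in\mathcal P$ at which their exponents differ, and let $\ell_0$ be the one with the smaller exponent. If there is one, call it $\ell_0$ and choose any third prime $p_3\in\mathcal P$. Put
\[
x_i=p_i^{-1-\operatorname{ord}_{p_i}\ell_0}\quad(i=1,2,3),\qquad D=p_1p_2p_3 .
\]
For every other $\ell\in Z$ one of the numbers $\ell x_i$ is an integer, and then $\nabla_{x_i}\omega_\ell=0$. Therefore
\[
\nabla_{x_1}\nabla_{x_2}\nabla_{x_3}\eta=\pm g_{\ell_0}^*(t\cdot\alpha'),\qquad\alpha'=\nabla_{\ell_0x_1}\nabla_{\ell_0x_2}\nabla_{\ell_0x_3}\alpha ,
\]
and $\ell_0x_i$ has denominator $p_i$. Multiply together the eight translates of $F_\bl\overline{F_{\tilde\bl}}$ by the subset sums of $x_1,x_2,x_3$, conjugating according to parity. We get a function $F$ that is automorphic, on a congruence subgroup, for the character of $g_{\ell_0}^*(t\cdot\alpha')$. Its defect is at most $G$, where $G$ is $16$ times the sum of the eight translates of $\cD F_\bl+\cD F_{\tilde\bl}$.

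Pass to the coordinate $\zeta=Dg_{\ell_0}(z)$ and put $N=12qD$. The eight translations are now by integers, so they normalize $\G(N)$. Consequently $g_{\ell_0}^*\alpha'$ becomes invariant under $\G(N)$, with periods in $\Z^n$. The mean of $G$ is $O(\delta)$. Since $\ell_0$ lies outside $\mathcal I(\bl)$ and $\mathcal I(\tilde\bl)$, we also have $\norm{\pr_{\ell_0,D}G}\ll\delta N^{-10}$.

We may thus apply Lemma \ref{local} with a constant multiple of $\delta$. As $\norm{\alpha'}_\infty\ll1$, the periods $w\in\Z^n$ along the generators satisfy
\[
|w|\le W,\qquad\norm{t\cdot w}_\Z\ll\sqrt\delta\,W,\qquad\text{where }W\asymp\log P .
\]
By Corollary \ref{surj} these vectors generate $\Z^n$. Choose $n$ independent ones. They span a sublattice of index at most $W^n$. A standard basis vector is congruent, modulo this sublattice, to a sum of at most $W^n$ of the vectors $w$. By Cramer's rule it is therefore a signed sum of $O(W^{2n})$ of them. Hence $\norm t_\Z\ll\sqrt\delta(\log P)^{2n+1}$, contrary to the hypothesis.
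\end{proof}

\section{Bounds on the sums $S(c,a_0;t,h)$}\label{minor}
We now prove Theorem \ref{sums}. Let $\mathcal E$ be the set of $c$ for which its conclusion fails. Let $X$ be large and $T=\log X$. By dyadic summation it suffices to show that $\mathcal E\cap(X,2X]$ has at most $\exp(\frac12T^{1-\kappa})$ elements. Suppose that it has more, and put $\tau=\exp(-2T^\kappa)$.

\subsection{Choice of the dilates}
For each $c\in\mathcal E\cap(X,2X]$ choose $a_0\in[1,q]$, $h$ and $t$ violating the bound. Since $|S|$ is periodic in $t$, we may take $t\in[-\frac12,\frac12]^n$. Since $[r]\ll T$, we may then round $t$ to a point of $\tau^2\Z^n$ and still have
\[
|S(c,a_0;t,h)|\ge2\tau X,\qquad\norm t_\Z\gg T^{-1/2+3\kappa}.
\]
All auxiliary primes below are congruent to $1$ modulo $q$. The sets of primes are chosen independently of $c$, and exist by the prime number theorem in progressions.

\emph{Case 1: $\norm t_\Z\le T^{-4\kappa}$.} Take $\lceil T\rceil$ disjoint sets, each of $\lceil T^{1-2\kappa}\rceil$ primes in $[T^3,2T^3]$. One of them, $\mathcal P$, contains no divisor of $c$. Put $c_0=1$, and let $\cL$ be the set of divisors of $\prod_{p\in\mathcal P}p$.

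\emph{Case 2: $\norm t_\Z>T^{-4\kappa}$.} Put $P=T^{16\kappa}$, $\nu=\lceil T^{13\kappa}\rceil$ and $J=\lceil20\sqrt T\rceil$. Take $\lceil T^{2\kappa}\rceil$ disjoint sets, each of $2\nu$ primes in $[P,2P]$. For one of them, $\mathcal P$, the largest divisor $c_0$ of $c$ composed of primes in $\mathcal P$ has $\log c_0\ll T^{1-2\kappa}$. Let $\cL$ be as in Proposition \ref{larget}.

In both cases write $c=c_0c_1$ and $M=qc_0^2\operatorname{lcm}(\cL)$. For small $\kappa$ we have $\log M\ll T^{1-2\kappa}\log T$. As $c_0\equiv1\bmod q$, the elements of $\Omega(c,a_0)$ are exactly the sums $r+\beta$, where $r\in\Omega(c_1,a_0)$ and $\beta\in[0,1)$ has denominator $c_0$. So for some $\beta$
\begin{equation}\label{onebeta}
\Big|\sum_{r\in\Omega(c_1,a_0)}e(t\cdot[r+\beta]+hr)\Big|\ge2\tau X/c_0 .
\end{equation}

Sort the denominators according to $a_0,h,t,\mathcal P,c_0,\beta$, the class of $c_1$ modulo $M$, and the quadrant containing the sum in \eqref{onebeta}. There are $\exp(O(T^{1-2\kappa}\log T))$ possibilities. Hence
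\[
R=\lceil\exp(\tfrac14T^{1-\kappa})\rceil
\]
denominators share all these data. Let $\mathcal C$ be the set of their parts $c_1$. Multiplication by $\ell\in\cL$ permutes $\Omega(c_1,a_0)$, since $(\ell,c_1)=1$ and $\ell\equiv1\bmod q$. Thus the hypotheses of Proposition \ref{chain} hold with $X/c_0$ in place of $X$.

\subsection{Choice of the parameters}
We take $k=\lceil T^{2\kappa}/\delta\rceil$. Since $\log(R/M)\ge\frac18T^{1-\kappa}$, Proposition \ref{chain} gives
\begin{equation}\label{final}
\exp(-CjT^{3\kappa}/\delta)\le e^{3T}\big(\Pi(j,\delta)+\exp(-\tfrac12T^{1+\kappa})\big).
\end{equation}

In Case 1 take $j=\lceil T^{3\kappa}\rceil$ and $\delta=\norm\omega^2\asymp|t|^2\gg T^{-1+6\kappa}$. Then $j\norm\omega_\infty\ll T^{-\kappa}$, so Proposition \ref{smallt} applies, with $\log L\gg T^{1-2\kappa}$.

In Case 2 take $j=\lceil T^{1-12\kappa}\rceil$ and $\delta=T^{-9\kappa}$. Proposition \ref{larget} applies if $\kappa$ is small, and $j\nu\ge T^{1+\kappa}$.

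In both cases $jT^{3\kappa}/\delta\ll T$ and $\Pi(j,\delta)\le\exp(-T^{1+\kappa}/C)$. This contradicts \eqref{final} for large $X$, and Theorem \ref{sums} is proved.\qed

\section{Frequencies near the origin}\label{major}
The results of this section hold for every large denominator.

\begin{prop}\label{gauss}
Let $c$ be large, $T=\log c$ and $|t|\le1$. For all $a_0$ and all intervals $I\subseteq\R/\Z$,
\[
\frac1{\#\Omega(c,a_0)}\sum_{r\in\Omega(c,a_0)\cap I}e(t\cdot[r])=|I|e^{-2\pi^2T\,t\cdot\Sigma t}+O\big(|t|\log^3T+|t|^3T+T^{-1}\big).
\]
\end{prop}

We show that the two integrals on the right of \eqref{split} are nearly Gaussian and nearly independent.

\subsection{Integrals over horocycles}
We use the standard device of solving a Poisson equation.

\begin{lem}\label{horo}
Let $\eta$ be a cuspidal form for $\G(q)$ with $\tau=\norm\eta_\infty\ll1$, and put $\lambda=4\pi^2\norm\eta^2$. If $I$ is an interval of length at most $q$ and $0<y\le1$, then
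\[
\int_Ie\Big(\int_{i\infty}^{x+iy}\eta\Big)dx=|I|y^\lambda+O\big(\tau+\tau^3\log(1/y)\big).
\]
\end{lem}
\begin{proof}
We first solve $\Delta g=|\eta|^2-\norm\eta^2$ on $\G(q)\backslash\HH$. Let $g_0$ be a fixed smooth function equal to the logarithm of the height near each cusp, so that $\Delta g_0=-1$ there. The product of $|\eta|^2-\norm\eta^2(1+\Delta g_0)$ with the area form extends smoothly to the compactified surface and has integral zero. So we may take for $g$ the sum of $\norm\eta^2g_0$ and a smooth function on that surface. The space of forms has finite dimension, so we can arrange
\[
|dg|\ll\tau^2,\qquad|g(z)|\ll\tau^2\log(2\operatorname{height}(z)).
\]
The height of $x+iy$ is at most $1/y$. It exceeds $Y\ge1$ only if $1\le c\le(yY)^{-1/2}$ and $|cx+d|\le(y/Y)^{1/2}$ for some integers $c,d$. This happens for a set of $x\in I$ of measure $O(1/Y)$. Hence $\int_I|g(x+iy)|dx\ll\tau^2$.

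Put $U(z)=e(\int_{i\infty}^z\eta)(1+4\pi^2g(z))$. As $\eta$ is harmonic,
\[
\Delta U+\lambda U\ll\tau^3+\tau^2|g|,\qquad|dU|\ll\tau(1+|g|).
\]
Let $\Psi(v)=\int_IU(x+ie^{-v})dx$ for $v\ge0$. Then $\Psi'\ll\tau$. Integrating the first estimate over $I$ gives
\[
\Psi''+\Psi'+\lambda\Psi\ll\tau^3+\tau(1+v)e^{-v},
\]
where the last term comes from $y^2\partial_xU$ at the ends of $I$. The function $\Theta=\Psi+\Psi'$ therefore has $\Theta'+\lambda\Theta$ bounded in the same way, and $\Theta(0)=|I|+O(\tau)$. So $\Theta(v)=|I|e^{-\lambda v}+O(\tau+\tau^3v)$. The integral in the lemma is $\Theta(\log(1/y))+O(\tau)$.
\end{proof}

\subsection{Independence of $a$ and its inverse}
We quote the following flattening theorem \cite[Theorem 2.4]{Zh}, see also \cite[Theorem 2.1]{KL}. For prime and squarefree moduli it goes back to \cite{BG,BGS}.

\begin{theorem}[Zhang]\label{zhang}
Given $\theta_1>0$, there are $\theta_2,\theta_3>0$ such that the following holds for large $Q$. Let $\sigma$ be a probability measure on $\SL(\Z/Q\Z)$ with $\norm\sigma_{\ell^2}>Q^{-11/8}$. Suppose that
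\begin{equation}\label{noncon}
\sigma\{x:\operatorname{tr}(gx)\equiv b\bmod Q_1\}<Q_1^{-\theta_1}
\end{equation}
for all divisors $Q_1>Q^{\theta_2}$ of $Q$, all $b$, and all matrices $g$ that are nonzero modulo each prime factor of $Q$. Then $\norm{\sigma*\sigma}_{\ell^2}<Q^{-\theta_3}\norm\sigma_{\ell^2}$.
\end{theorem}

We deduce a version of \cite[Theorem D]{KL} in which the shifts may be shorter than any power of $c$. The argument is that of Bourgain and Gamburd \cite{BG}, with an escape argument of the kind used in \cite{Va}.

\begin{lem}\label{decor}
There are constants $C,\theta_4>0$ such that the following holds for all large integers $H$. Let $F$ be a function on $\R/\Z$ with $|F|\le2$, integral zero and total variation at most $V$. Let $G$ be a function on $\Z/c\Z$ with $|G|\le1$ and $\sum_d|G(d+q)-G(d)|\le V$. Then
\[
\sum_{ad\equiv1\bmod c}F(a/c)G(d)\ll cH^{-\theta_4}+H^CV .
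\]
\end{lem}
\begin{proof}
Let $\sigma_+$ be the uniform measure on the $u(qh)$ with $|h|\le H$, and $\sigma_-$ that on their transposes. Put $\sigma=\sigma_+*\sigma_-*\sigma_-*\sigma_+$. The matrix $u(q)$ and its transpose generate a free group. The set of reduced words not beginning with a power of $u(q)$ has disjoint translates under these powers. Its complement has disjoint translates under the powers of the transpose. So $\sigma_+*\sigma_-$ has norm at most $2(2H+1)^{-1/2}$ in the regular representation. It follows that $\sigma^{*k}$ gives mass at most $(2/H)^k$ to every coset of an amenable subgroup.

Let $\mu_d(k)$ be the supremum of $\sigma^{*k}(W)$ over affine subspaces $W$ of $M_2(\C)$ of dimension at most $d\le3$, and put $\mu_{-1}=0$. If $W$ meets $\SL(\C)$, its stabilizer under left multiplication is a proper algebraic subgroup, hence virtually solvable. By Cauchy--Schwarz,
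\[
\sigma^{*2k}(W)^2\le\sum_{x,x'}\sigma^{*k}(x)\sigma^{*k}(x')\,\sigma^{*k}(x^{-1}W\cap x'^{-1}W)\le\mu_{d-1}(k)+(2/H)^k .
\]
Hence $\mu_3(16k)\le2(2/H)^{k/16}$.

Let $Q_1\ge H^{800}$ and $k=\lfloor\log Q_1/(400\log H)\rfloor$. The matrices in the support of $\sigma^{*16k}$ have entries at most $Q_1^{1/5}$. If five of them satisfy the congruence in \eqref{noncon}, the determinant with rows $(x,1)$ is divisible by $Q_1$ and smaller than $Q_1$, so it vanishes. All solutions therefore lie in one affine hyperplane. This proves \eqref{noncon} for $\sigma^{*16k}$ with an absolute $\theta_1$. It persists for higher powers, since the family of congruences is stable under translation.

Put $Q_0=H^{800/\theta_2}$. For $Q\ge Q_0$, a bounded number of applications of Theorem \ref{zhang} gives $k\ll\log Q/\log H$ such that $\sigma^{*k}$ modulo $Q$ has $\ell^2$-norm at most $Q^{-11/8}$. Let $\varrho$ be an irreducible representation of $\SL(\Z/Q\Z)$ of exact level $Q$. It is well known that $\dim\varrho\ge Q^{1-o(1)}$: the operator $\varrho(u(1))$ has an eigenvalue of order $\gg Q$, and conjugation by diagonal matrices produces $Q^{1-o(1)}$ others. Plancherel's formula gives $\dim\varrho\cdot\norm{\varrho(\sigma)}^{2k}\le Q^{1/4}$. Therefore
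\begin{equation}\label{gap}
\norm{\varrho(\sigma_+)\varrho(\sigma_-)}=\norm{\varrho(\sigma)}^{1/2}\le H^{-\theta_4}.
\end{equation}

Regard $F$ and $G$ as functions on $\mathbb P^1(\Z/c\Z)$, supported on the points $[a:1]$ and $[1:d]$ respectively. The sum in the lemma is $\sum FG$. Replacing $F$ by $\sigma_+F$ and $G$ by $\sigma_-G$ changes it by $O(HV)$. The components of level at least $Q_0$ then contribute $O(cH^{-\theta_4})$, by \eqref{gap}.

On the other components the eigenvalues of $u(1)$ have order less than $Q_0$. There are at most $Q_0^2$ frequencies $h/c$ of such order. For each of them $\sum_aF(a/c)e(ha/c)\ll Q_0V$, by partial summation if $h\not\equiv0$, and because $\int F=0$ if $h\equiv0$. So the projection of $F$ to these components has $\ell^2$-norm $O(Q_0^2Vc^{-1/2})$, and it contributes $O(Q_0^2V)$.
\end{proof}

\subsection{Proof of Proposition \ref{gauss}}
Use Lemma \ref{lifts} with $M=q$ and $\mathcal C=\{c\}$. Let $d_0$ be the common class of $d$ modulo $q$. Put $\omega=t\cdot\alpha$. The form $\omega'=\gamma_r^*\omega$ does not depend on $r$. It is invariant under $\G(q)$, and also under $u(w)$ with $w=q/(c,q)$, since $\gamma_ru(w)\gamma_r^{-1}\in\G_1(q)$. Let $y=\exp(\log^3T)/c$ and
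\[
F(x)=1_I(x)\,e\Big(\int_{i\infty}^{x+iy}\omega\Big),\qquad G_1(x)=e\Big(-\int_{i\infty}^{-x+iy}\omega'\Big).
\]
These functions have periods $1$ and $w$, and variation $O(1/y)$ over a period. As $wc=\operatorname{lcm}(c,q)$, we can define $G$ on $\Z/c\Z$ by $G(d)=G_1(d/c)$ for integers $d\equiv d_0\bmod q$, and $G=0$ on the classes containing no such integer. By \eqref{split},
\[
\sum_{r\in\Omega(c,a_0)\cap I}e(t\cdot[r])=\sum_{ad\equiv1\bmod c}F(a/c)G(d)+O\big(\#\Omega(c,a_0)|t|\log^3T\big).
\]
We apply Lemma \ref{decor} to $F-\int F$ with $H=\lceil\exp(\log^2T)\rceil$. The sum on the right becomes $\int F\cdot\sum_{(d,c)=1}G(d)+O(cT^{-2})$.

Detect the condition $(d,c)=1$ by M\"obius inversion over squarefree $b\mid c$ prime to $q$. For each $b$ we sum $G_1$ over $wc/(bq)$ equally spaced points. Replacing $G_1$ by its mean costs $O(\min(1/y,c/b))$. With $\vartheta=1/\log T$ the total cost is
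\[
\ll c\,(cy)^{-\vartheta}\prod_{p\mid c}(1+p^{\vartheta-1})\le c\,e^{-\log^2T}T^{O(1)}\ll cT^{-2},
\]
because $c$ has at most $2T$ prime factors. Since $\#\Omega(c,a_0)\gg c/T$, the average in the proposition equals
\[
\int_0^1F\cdot\frac1w\int_0^wG_1+O\big(|t|\log^3T+T^{-1}\big).
\]
Lemma \ref{horo} evaluates both integrals, with the same $\lambda$. Finally $2\lambda=8\pi^2\norm\omega^2=2\pi^2t\cdot\Sigma t$, and $y^{2\lambda}=e^{-2\lambda T}+O(|t|^2\log^3T)$.\qed

\section{Distribution results}\label{distribution}
Choose $\kappa\le\varepsilon/(3n+9)$ small enough for Theorem \ref{sums}. Let $\mathcal E$ be the set given there, enlarged by finitely many small integers. Fix $c\notin\mathcal E$ and write
\[
T=\log c,\qquad t_0=T^{-1/2+3\kappa},\qquad S_I(t)=\sum_{r\in\Omega(c,a_0)\cap I}e(t\cdot[r]).
\]
Replace $1_I$ by its Fej\'er mean of degree $H=\lfloor e^{T^\kappa}\rfloor$. The error, summed over all $a/c$, is $O(c\log H/H)$. The Fourier coefficients have absolute sum $O(\log H)$. So Theorem \ref{sums} gives
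\begin{equation}\label{interval}
S_I(t)\ll c\,e^{-T^\kappa/2}\qquad\text{for }\norm t_\Z\ge t_0 .
\end{equation}

\subsection{Residue classes}
The count in Theorem \ref{residues} equals
\[
N^{-n}\sum_{t\in N^{-1}\Z^n/\Z^n}e(-t\cdot m)S_I(t).
\]
The term $t=0$ is the main term. Every other $t$ has $\norm t_\Z\ge1/N\ge t_0$, so \eqref{interval} proves the theorem.\qed

\subsection{The local limit theorem}
Since $[r]-m\in\Z^n$, we have
\[
\#\{r\in\Omega(c,a_0)\cap I:[r]=m\}=\int_{[-1/2,1/2]^n}e(-t\cdot m)S_I(t)\,dt .
\]
Divide by $\#\Omega(c,a_0)\gg c/T$. By \eqref{interval} the range $|t|\ge t_0$ contributes less than any power of $1/T$. On $|t|<t_0$ we insert Proposition \ref{gauss}. Its error term contributes
\[
\ll t_0^n\,T^{-1/2+9\kappa}\le T^{-n/2-1/2+\varepsilon}.
\]
The integral of the main term extends to $\R^n$ at negligible cost, and
\[
\int_{\R^n}e(-t\cdot m)e^{-2\pi^2T\,t\cdot\Sigma t}dt=\frac{\exp(-m\cdot\Sigma^{-1}m/(2T))}{(2\pi T)^{n/2}\sqrt{\det\Sigma}} .
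\]
This proves Theorem \ref{llt}.\qed

\subsection{Vanishing and attained values}
We end with two immediate consequences of Theorem \ref{llt}.

\begin{cor}
Let $0<\varepsilon<1/3$ and let $c\to\infty$ outside $\mathcal E$.
\begin{enumerate}
\item[(i)] If $0\in\Lambda(c,a_0)$, the proportion of $r\in\Omega(c,a_0)$ with $[r]=0$ is asymptotic to $(2\pi\log c)^{-n/2}(\det\Sigma)^{-1/2}$. For the plus or minus symbol of an elliptic curve this is $(2\pi\Sigma\log c)^{-1/2}$.
\item[(ii)] Fix an interval $I$ of positive length. For large $c$, every $m\in\Lambda(c,a_0)$ with
\[
m\cdot\Sigma^{-1}m\le(1-3\varepsilon)\log c\,\log\log c
\]
equals $[r]$ for some $r\in\Omega(c,a_0)\cap I$.
\end{enumerate}
\end{cor}

\end{document}
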